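# A SPLITTING THEOREM FOR NORMED LATTICES AND THE TRANSFERENCE CONSTANTS OF MAHLER AND KHINTCHINE

Claude

*Autonomous unpublished manuscript*

We prove that Mahler's transference inequality for all successive minima, and Khintchine's quantitative form of Kronecker's theorem, hold with a constant of order $n$ for every norm on $\mathbb R^n$. This order is optimal for every norm, and it removes the logarithm from Banaszczyk's bounds. Both results follow from a splitting theorem: every lattice has a subspace $F$ such that the lattice is dense in $F$ and the dual lattice is dense in $F^\perp$. The main estimate gives exponential weights to the dilates of the unit ball and compares vanishing orders of polynomials with sums of independent exponential variables.

**1. Introduction.** Let $K\subset\mathbb R^n$ be a symmetric convex body, with norm $\|\cdot\|_K$ and polar $K^\circ$. Let $\Lambda$ be a lattice of full rank, with dual $\Lambda^*$. The successive minimum $\lambda_i(\Lambda,K)$ is the least $r$ for which $rK$ contains $i$ linearly independent points of $\Lambda$. The covering radius $\mu(\Lambda,K)$ is the maximum over $x$ of $\operatorname{dist}_K(x,\Lambda)$. We recall the classical inequality

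$$\lambda_n(\Lambda,K)\le 2\mu(\Lambda,K).\tag{1}$$

A *lattice subspace* is a subspace spanned by points of $\Lambda$, and $\|a\|_{\mathbb T}$ is the distance from $a\in\mathbb R$ to $\mathbb Z$.

Transference theorems compare $(\Lambda,K)$ with $(\Lambda^*,K^\circ)$. Mahler [20] showed that the products $\lambda_i(\Lambda,K)\lambda_{n+1-i}(\Lambda^*,K^\circ)$ are bounded in terms of $n$. Khintchine [15] showed that the distance from a point to $\Lambda$ is detected by a single dual vector, up to a factor depending on $n$. Their constants were of factorial size.

Using Gaussian measures on lattices, Banaszczyk obtained constants of order $n$ for ellipsoids [2], and treated $\ell_p^n$-balls in [3]. In [4] he proved that for every $K$ the best constants lie between $cn$ and $Cn(1+\log n)$. We know of no later improvement of this general upper bound. We close the gap.

THEOREM 1. *There is an absolute constant $C$ such that the following hold for every $n$, every symmetric convex body $K\subset\mathbb R^n$ and every lattice $\Lambda$ of full rank.*

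(i) *For every $1\le i\le n$,*
$$\lambda_i(\Lambda,K)\,\lambda_{n+1-i}(\Lambda^*,K^\circ)\le Cn.$$

(ii) *For every $x\in\mathbb R^n$,*
$$\operatorname{dist}_K(x,\Lambda)\le Cn\sup_{y\in\Lambda^*\setminus\{0\}}\frac{\|\langle x,y\rangle\|_{\mathbb T}}{\|y\|_{K^\circ}}.$$

Part (ii) also bounds the third constant studied in [4], namely $\mu(\Lambda,K)\lambda_1(\Lambda^*,K^\circ)$. Through (1), a bound on that product gives only the extreme indices $i=1,n$ of part (i).

Recent work has concentrated on estimating $\mu$ by volumes of projections, as proposed by Kannan and Lovász [14]. Reis and Rothvoss [23] did so within a factor $O(\log^3 n)$, and Letwin, Reis and Rothvoss [18] within $O(\log^{3/2}n)$. An example in [14] shows that any such estimate must lose a factor $\log n$. We avoid this loss by working with the lattice and its dual at the same time. The following theorem is proved in Section 4, and Theorem 1 is deduced from it in Sections 4.1 and 4.2.

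THEOREM 2. *Let $t,t^*>0$ satisfy $tt^*\ge10^4n$. Then there is a lattice subspace $F$ such that*
$$\mu(\Lambda\cap F,\,K\cap F)\le t\qquad\text{and}\qquad\mu(\Lambda^*\cap F^\perp,\,K^\circ\cap F^\perp)\le t^*.$$

Each covering radius is computed inside the corresponding subspace, and is $0$ if that subspace is $\{0\}$. Section 3 contains the one-sided statement behind Theorem 2.

THEOREM 3. *For every $t>0$ there is a lattice subspace $F$, of some codimension $d$, such that $\mu(\Lambda\cap F,K\cap F)\le t$ and, if $d\ge1$,*
$$d!\,\frac{\operatorname{vol}_d(\Pi K)}{\det(\Pi\Lambda)}\le\Big(\frac{2(n+1)}{t}\Big)^d,$$
*where $\Pi$ is the quotient map onto $\mathbb R^n/F$.*

The volume bound rests on an idea of Barthe, Guédon, Mendelson and Naor [5]. They realize the uniform measure on $B_p^n$ through independent coordinates and one additional exponential variable, and they compare sections with a model by stochastic ordering. We use the case $p=1$. Instead of one dilate of $K$ we take all of them, with exponential weights. Each fiber that arises can then be compared separately with a vector of independent exponential variables, and the comparison does not involve the ambient dimension. This is done in Section 2.

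The other ingredients come from complex geometry. We minimize a log discrepancy plus the logarithm of an exponential sum, a functional related to the $H$-invariant [7] and the normalized volume [19]. The scheme of minimizing over bases and controlling the center by a first variation is borrowed from the proof of Fujita's freeness conjecture announced in [22], although no statement of that paper is used. Earlier work on that conjecture includes [9, 10], and an analogous reduction to subgroups appears for abelian varieties in [11]. Bases adapted to two valuations are used as in [1], and Lemma 3 follows the convexity argument of [25]. Hörmander's theorem was applied to convex bodies by Nazarov [21]. The extremal subspace in Section 4 is modeled on the canonical filtration of a lattice [8, 23].

**2. Exponential weights on dilates.** Let $E_1,\dots,E_d,Z$ be independent standard exponential variables, and let $\Delta=\{\beta\in[0,\infty)^d;\ |\beta|\le1\}$, where $|\beta|=\sum\beta_i$. Put $\kappa=E_1+\dots+E_d+Z$. By the representation in [5], given $\kappa$ the vector $(E_1,\dots,E_d)$ is uniform on $\kappa\Delta$. In other words, if a point $\beta$ of the dilate $k\Delta$ receives the weight $e^{-k}$, then its coordinates are independent exponential variables.

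We show that this model is extremal among families of sets that grow at least as fast. We write $\mathbb N=\{0,1,\dots\}$ and $G_d=E_1+\dots+E_d$.

LEMMA 1. *Let $d,\ell\ge1$ be integers and let $\rho,\tau>0$. Let $B_0\subset B_1\subset\cdots$ be finite subsets of $\mathbb N^d$, not all empty, with $\sum_k e^{-\tau k}\#B_k<\infty$. Put $r_k=(d!\,\#B_k)^{1/d}$, and assume that*
$$r_{k+\ell}\ge r_k+\ell\rho\qquad\text{whenever }r_k>0.$$
*Choose a pair $(k,\beta)$ with $\beta\in B_k$, with probability proportional to $e^{-\tau k}$. Then for every $x\ge0$,*
$$P(|\beta|+d>x)\ge e^{-\tau\ell}\,P(\rho G_d/\tau>x).$$

PROOF. The cubes $\beta+[0,1)^d$ with $\beta\in\mathbb N^d$ and $|\beta|+d\le x$ are disjoint subsets of $x\Delta$. Hence at least $(r_k^d-x^d)_+/d!$ points of $B_k$ satisfy $|\beta|+d>x$. For $y\ge0$ let $k(y)=\min\{k;\ r_k>y\}$. Then
$$\sum_k e^{-\tau k}(r_k^d-x^d)_+=\frac d{1-e^{-\tau}}\int_x^\infty y^{d-1}e^{-\tau k(y)}\,dy.$$

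The variable $Y=\rho G_d/\tau$ has density proportional to $y^{d-1}e^{-\tau y/\rho}$. Set $g(y)=e^{\tau y/\rho-\tau k(y)}$. The last identity, used at $x$ and at $0$, gives
$$P(|\beta|+d>x)\ge\frac{\mathbb E\,g(Y)\mathbf 1_{\{Y>x\}}}{\mathbb E\,g(Y)}.\tag{2}$$

The function $k(\cdot)$ is nondecreasing and $k(y+\ell\rho)\le k(y)+\ell$. Therefore $g(y')\ge e^{-\tau\ell}g(y)$ whenever $y'\ge y$. Comparing $Y$ with an independent copy, we get
$$\mathbb E\big[g(Y)\mathbf 1_{\{Y>x\}}\big]\,P(Y\le x)\ge e^{-\tau\ell}\,\mathbb E\big[g(Y)\mathbf 1_{\{Y\le x\}}\big]\,P(Y>x).$$
Adding $\mathbb E[g(Y)\mathbf 1_{\{Y>x\}}]P(Y>x)$ to both sides shows that the ratio in (2) is at least $e^{-\tau\ell}P(Y>x)$. □

**3. Covering sections and small projections.** In this section we prove Theorem 3. By linear invariance and homogeneity we may assume that $\Lambda=\mathbb Z^n$ and $t=2$. The body $K$ is fixed, and implicit constants may depend on it.

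Let $T=(\mathbb C^*)^n$, and for $k\in\mathbb N$ consider the space of Laurent polynomials
$$V_k=\operatorname{span}\{z^a;\ a\in kK\cap\mathbb Z^n\}.$$
We have $1\in V_k\subset V_{k+1}$ and $V_kV_l\subset V_{k+l}$. The dimension $N_k$ of $V_k$ is $O((k+1)^n)$.

3.1. *Valuations.* By a *valuation* we mean a quasi-monomial valuation centered on $T$, including the trivial one. Such a valuation is given by the following data:

- a proper birational map $Y\to T$ with $Y$ smooth;
- local coordinates $\zeta_1,\dots,\zeta_n$ at a point of $Y$, in which the Jacobian of this map is a unit times $\prod\zeta_i^{a_i-1}$;
- a vector $\xi\in[0,\infty)^n$.

Then $v(f)$ is the least value of $\langle\xi,\gamma\rangle$ over the monomials $\zeta^\gamma$ occurring in $f$. The *log discrepancy* $A(v)=\sum a_i\xi_i$ depends only on $v$. The *center* $Z(v)$ is the irreducible subvariety of $T$ whose ideal is $\{f;\ v(f)>0\}$. For an ideal $\mathfrak a=(f_1,\dots,f_r)$ we put $v(\mathfrak a)=\min v(f_i)$ and $|\mathfrak a|^2=\sum|f_i|^2$.

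We use three known facts, on $T$ and on tori of smaller dimension.

**(V1)** [12] Let $Y\to T$ be a log resolution of a product $s_1\cdots s_N$. For each $v$ there is a valuation $\bar v$, monomial in the local equations of the normal crossing divisor on $Y$, such that $A(\bar v)\le A(v)$ and $\bar v(s_j)=v(s_j)$ for all $j$.

**(V2)** [17, Section 9.3] Let $q_j\ge0$. The function $\prod|\mathfrak a_j|^{-2q_j}$ is integrable near $z$ if and only if $\sum q_jv(\mathfrak a_j)<A(v)$ for every nontrivial $v$ with $z\in Z(v)$.

**(V3)** If $(\sum|f_j|^2)^{-q}$ is integrable near $z$, then so is $\prod|f_j|^{-2q_j}$ for some $q_j\ge0$ with $\sum q_j=q$. This is the summation formula for multiplier ideals of Takagi and Jow–Miller [13], read at the point $z$.

A basis of $V_k$ is *adapted* to $v$ if each subspace $\{f\in V_k;\ v(f)\ge\lambda\}$ is spanned by a part of it. Two filtrations of a vector space have a common adapted basis, so the same holds for two valuations.

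For any basis $(s_j)$, the number of $j$ with $v(s_j)\ge\lambda$ is at most the dimension of the corresponding subspace. Hence $\sum e^{-v(s_j)}$ is minimal exactly for the adapted bases.

3.2. *A variational problem.* Let $c\ge1$ be an integer and put $m=c^{n+3}$. A *frame* $\mathbf s=(s_j)$ consists of a basis of $V_k$ for each $0\le k\le m$. We write $k_j$ for the level to which $s_j$ belongs. For a frame $\mathbf s$, a valuation $v$ and $\tau\ge0$, define
$$\Phi_c(\mathbf s,v,\tau)=c\,(A(v)+\tau)+\log\sum_je^{-\tau k_j-v(s_j)}.$$
Let $\phi_c$ be the infimum of $\Phi_c$. The term of level $0$ equals $1$, so $\phi_c\ge0$.

LEMMA 2. *The infimum $\phi_c$ is attained. In a minimizer the frame is adapted to $v$, and it may be replaced by any other adapted frame.*

PROOF. Fix a frame and a log resolution of $\prod s_j$. By (V1) it suffices to minimize over the weights $\xi$ on this resolution and over $\tau$. These range over finitely many closed orthants, on which $\Phi_c$ is continuous and at least $c(\sum\xi_i+\tau)$. So the minimum for this frame exists. It depends only on the numerical data of the resolution: which components meet, their log discrepancies, and the orders of the $s_j$ along them.

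The frames form an algebraic variety. Over any irreducible subvariety, resolve the universal divisor. By generic smoothness, over a dense open subset the fibers are log resolutions with the same numerical data. By Noetherian induction, the minimum takes only finitely many values as the frame varies. Thus $\phi_c$ is attained. The last assertion follows from the end of Section 3.1. □

The sum of two valuations need not be a valuation, but it may still be used as a competitor.

LEMMA 3. *If $Z(u)\cap Z(v)\ne\emptyset$, then for every frame and every $\tau\ge0$,*
$$\phi_c\le c\,(A(u)+A(v)+\tau)+\log\sum_je^{-\tau k_j-u(s_j)-v(s_j)}.$$

PROOF. Put $a=A(u)+A(v)$, $\lambda_j=u(s_j)+v(s_j)$ and $J=\{j;\ \lambda_j>0\}$. The claim is clear if $u$ or $v$ is trivial. If $J$ is empty, it follows by testing the trivial valuation. Otherwise fix $z\in Z(u)\cap Z(v)$ and $R>0$, and let $e_j=\lceil R/\lambda_j\rceil$ and $f_j=s_j^{e_j}$ for $j\in J$.

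Suppose that $q_j\ge0$ and $\sum_Jq_j=a/R$. Then $\sum q_j(u(f_j)+v(f_j))\ge a$. So either $\sum q_ju(f_j)\ge A(u)$ or $\sum q_jv(f_j)\ge A(v)$. By (V2), $\prod|f_j|^{-2q_j}$ is not integrable near $z$.

By (V3), the function $(\sum|f_j|^2)^{-a/R}$ is not integrable near $z$ either. By (V2) there is a nontrivial valuation $w$ with $(a/R)\min_Jw(f_j)\ge A(w)$. Rescale it so that $A(w)=a$. Then $w(s_j)\ge R/e_j$ for $j\in J$, and $w(s_j)\ge0$ for all $j$. Insert these bounds in $\phi_c\le\Phi_c(\mathbf s,w,\tau)$ and let $R\to\infty$. □

For each $c$ fix a minimizer, and call its last coordinate $\tau_c$.

LEMMA 4. *We have $\liminf_{c\to\infty}c\tau_c\le n+1$, and $\tau_c\ge c^{-n-2}$ for all large $c$.*

PROOF. The trivial valuation and $\tau=1/c$ give $\phi_c\le(n+1)\log c+O(1)$. Using the minimizer of $\Phi_c$, with its highest levels deleted, as a competitor for $\Phi_{c-1}$ gives $\phi_{c-1}\le\phi_c-\tau_c$. Therefore
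$$\tau_2+\dots+\tau_c\le(n+1)\log c+O(1),$$
which implies the first assertion.

Since $1\in V_k$, each level contains an element with $v(s_j)=0$. Hence $\sum_{k\le m}e^{-\tau_ck}\le e^{\phi_c}=O(c^{n+1})$. If $\tau_c<c^{-n-2}$, the sum is at least $c^{n+2}/e$, which is impossible for large $c$. □

From now on $c$ is large and $\tau=\tau_c$. The next step uses the invariance of the problem under translations of $T$.

PROPOSITION 5. *After a unimodular change of coordinates, we can write $T=S\times H$ with $S=(\mathbb C^*)^{n-d}$, $H=(\mathbb C^*)^d$ and $z=(x,y)$, and find a minimizer $(\mathbf s,v,\tau)$ with the following properties.*

(a) *$s_j=f_j(x)y^{b_j}$, where $f_j$ is a Laurent polynomial and $b_j\in\mathbb Z^d$.*

(b) *$v$ is monomial on $Y\times H$, where $Y\to S$ is a log resolution, and its nonzero weights involve only coordinates on $Y$.*

(c) *$Z(v)=\{x_0\}\times H$ for some $x_0\in S$.*

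PROOF. Start with any minimizer. For $g\in T$ define $v^g(f)=v(f(g\,\cdot))$. Translations preserve each $V_k$. Thus $v^g$, with an adapted frame and the same $\tau$, is again a minimizer, and its center is $gZ(v)$. Let $G$ be the set of $g$ for which $v^g=v$ on $V_m$. It is the stabilizer of finitely many subspaces of $V_m$, hence a closed subgroup. Its identity component $H$ is a subtorus.

We claim that $Z(v)$ lies in a coset of $H$. Take $z,z'\in Z(v)$ and $g=z'z^{-1}$, so that the centers of $v$ and $v^g$ meet. Choose a frame adapted to both, and apply Lemma 3 to $v/2$ and $v^g/2$. By the arithmetic–geometric mean inequality, the right-hand side in that lemma is smaller than $\phi_c$ unless $v(s_j)=v^g(s_j)$ for all $j$. So these equalities hold, and $g\in G$. Since $Z(v)$ is irreducible, the claim follows.

Choose coordinates in which $T=S\times H$. The subspaces $\{f\in V_k;\ v(f)\ge\lambda\}$ are $H$-invariant. Hence there is an adapted frame consisting of eigenvectors of $H$, which is (a).

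Let $Y\to S$ be a log resolution of $\prod f_j$, and let $\bar v$ be given by (V1) on $Y\times H$. Then $(\mathbf s,\bar v,\tau)$ is a minimizer satisfying (b), and $Z(\bar v)=Z'\times H$ for some $Z'\subset S$. By Lemma 2 the frame is adapted to $\bar v$. Thus $\bar v=v$ on $V_m$, and the two valuations define the same group $G$. The claim, applied to $\bar v$, shows that $Z'$ is a point. □

Let $F=\mathbb R^{n-d}\times\{0\}$ in these coordinates, and let $\Pi$ be the projection onto the last $d$ coordinates. A minimizer defines probabilities
$$p_j=\frac{e^{-\tau k_j-v(s_j)}}{\sum_ie^{-\tau k_i-v(s_i)}}.$$
Differentiating $\Phi_c$ with respect to $\tau>0$ and along the ray through $v$ gives
$$\sum_jp_jk_j=c,\qquad\sum_jp_jv(s_j)=cA(v).\tag{3}$$

3.3. *The section.* We use Hörmander's theorem in the following form [6, Chapter 5]. Let $S$ be a Stein manifold of dimension $r$ with a Kähler form $\omega$, and let $\varphi$ be plurisubharmonic with $i\partial\bar\partial\varphi\ge\omega$. Then every $\bar\partial$-closed $(r,1)$-form in $L^2(e^{-\varphi})$ is $\bar\partial$ of an $(r,0)$-form in $L^2(e^{-\varphi})$. The norm of an $(r,0)$-form does not depend on $\omega$.

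PROPOSITION 6. *We have $\mu(\mathbb Z^n\cap F,K\cap F)\le2$.*

PROOF. We may assume that $r=n-d\ge1$. We regard $v$ as a nontrivial valuation on $S$ with center $\{x_0\}$, and put $q_j=p_j/c$.

Let $u$ be a valuation on $S$ with $x_0\in Z(u)$, extended to $T$ by giving weight zero to the coordinates on $H$. Apply Lemma 3 to $\varepsilon u$ and $v$. Equality holds at $\varepsilon=0$, so differentiating there and using (3) gives
$$\sum_jq_ju(f_j)\le A(u),\qquad\sum_jq_jv(f_j)=A(v).\tag{4}$$

Let $b=\sum q_jb_j$ and $Q=\{a\in\mathbb R^r;\ (a,b)\in K\}$. If $a_j$ is an exponent occurring in $f_j$, then $(a_j,b_j)\in k_jK$. Since $\sum q_jk_j=1$, we have $\sum q_ja_j\in Q$. Write $\eta=(\log|x_i|)_{i\le r}$, and let $h_Q$ be the support function of $Q$. It follows that
$$\sum_jq_j\log|f_j(x)|\le h_Q(\eta)+O(1).\tag{5}$$

Fix $a_0\in\mathbb R^r$ and $0<\varepsilon<1$. Let $\mathfrak m$ be the maximal ideal of $x_0$, and put $\sigma=A(v)/v(\mathfrak m)$. Define
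$$\varphi=2(1-\varepsilon)\sum_jq_j\log|f_j|+2\varepsilon\sigma\log\|x-x_0\|_2+2\langle a_0,\eta\rangle+\varepsilon\sqrt{1+\|\eta\|_2^2}.$$
Each term is plurisubharmonic, and the last one is the potential of a Kähler form on $S$.

By (4) and (V2), the function $\prod|f_j|^{-2(1-\varepsilon)q_j}$ is integrable on a small ball $U$ around $x_0$. So $e^{-\varphi}$ is integrable on compact subsets of $U\setminus\{x_0\}$. It is not integrable near $x_0$, because
$$(1-\varepsilon)\sum q_jv(f_j)+\varepsilon\sigma v(\mathfrak m)=A(v).$$
By (5) there is $R$, independent of $\varepsilon$, such that
$$\varphi\le2h_{Q'}(\eta)+O(1),\qquad Q'=Q+a_0+\varepsilon RB_2^r.$$

Let $\chi$ be smooth, compactly supported in $U$ and equal to $1$ near $x_0$. Put $\Omega=\bigwedge dx_i/x_i$, and apply Hörmander's theorem to $\bar\partial\chi\wedge\Omega$. We get a function $\psi$ with $\bar\partial\psi=\bar\partial\chi$ and
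$$\int|\psi|^2e^{-\varphi}\,d\eta\,d\vartheta<\infty,$$
where $\vartheta=(\arg x_i)$. Near $x_0$ the function $\psi$ is holomorphic and $e^{-\varphi}$ is not integrable, so $\psi(x_0)=0$. Thus $f=\chi-\psi$ is a nonzero holomorphic function on $S$, and $\int|f|^2e^{-2h_{Q'}(\eta)}\,d\eta\,d\vartheta<\infty$.

Let $x^a$ occur in the Laurent series of $f$. By Parseval's identity,
$$\int_{\mathbb R^r}e^{2\langle a,\eta\rangle-2h_{Q'}(\eta)}\,d\eta<\infty.$$
This forces $a\in Q'$, since otherwise the exponent is positive on an open cone. Letting $\varepsilon\to0$, we see that $Q+a_0$ contains a point of $\mathbb Z^r$.

As $a_0$ was arbitrary, $Q+\mathbb Z^r=\mathbb R^r$. Finally, $(Q-Q)\times\{0\}\subset2K\cap F$, so $2K\cap F$ contains a translate of $Q$. □

3.4. *The projection.* It remains to bound the volume of $\Pi K$. This is where Lemma 1 enters.

PROOF OF THEOREM 3. The subspace $F$ depends on $c$. By Proposition 6 and (1), it is spanned by points of the finite set $4K\cap\mathbb Z^n$. By Lemma 4 we can therefore let $c\to\infty$ along a sequence on which $F$ is constant and $\limsup c\tau\le n+1$. We use the same coordinates $(x,y)$ for all these $c$.

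If $d=0$ we are done. Otherwise fix $0<\rho<(d!\operatorname{vol}_d\Pi K)^{1/d}$. We must show that $\rho\le n+1$.

Choose an integer $\ell_0$ with $[-1,1]^n\subset\ell_0K$. For $k\ge\ell_0$, rounding coordinates shows that $\Pi(kK\cap\mathbb Z^n)$ contains $(k-\ell_0)\Pi K\cap\mathbb Z^d$. So there is an integer $\ell>\ell_0$, independent of $c$, such that
$$h:=\#\,\Pi\big((\ell-\ell_0)K\cap\mathbb Z^n\big)\quad\text{satisfies}\quad(d!\,h)^{1/d}\ge\ell\rho.\tag{6}$$

Let $\zeta$ be the coordinates on $Y$ that define $v$, with weights $\xi$, and put $\theta_i=y_i-1$. Expand Laurent polynomials in the monomials $\zeta^\alpha\theta^\beta$. Order the pairs $(\alpha,\beta)\in\mathbb N^{n-d}\times\mathbb N^d$ first by $\langle\xi,\alpha\rangle$, then by $|\beta|$, and then lexicographically. This is a monomial order. Each nonzero $f$ has a least exponent, and least exponents add under multiplication.

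Let $B_k(\alpha)$ be the set of $\beta$ for which $(\alpha,\beta)$ is the least exponent of an element of $V_k$. These sets increase with $k$, and
$$\sum_\alpha\#B_k(\alpha)=N_k,\qquad B_k(\alpha)+B_l(0)\subset B_{k+l}(\alpha).\tag{7}$$

We first check the growth condition of Lemma 1. Since $\theta^\beta\in V_{\ell_0}$ for $\beta\in\{0,1\}^d$, we have $\{0,1\}^d\subset B_{\ell_0}(0)$.

Next, the restrictions of $V_{\ell-\ell_0}$ to $\{x_0\}\times H$ form a space of dimension $h$. If $f$ has a nonzero restriction, then $f$ has the same least exponent as $f(x_0,y)$, because $v(f-f(x_0,y))>0$. Hence $\#B_{\ell-\ell_0}(0)\ge h$.

For finite nonempty $B,B'\subset\mathbb Z^d$, the Brunn–Minkowski inequality for $B+[0,1]^d$ and $B'+[0,1]^d$ reads
$$\big(\#(B+B'+\{0,1\}^d)\big)^{1/d}\ge(\#B)^{1/d}+(\#B')^{1/d}.$$
Together with (6) and (7), this shows that each family $(B_k(\alpha))_k$ that is not identically empty satisfies the assumptions of Lemma 1.

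Let $\tilde P$ be the probability on triples $(k,\alpha,\beta)$, with $k\in\mathbb N$ and $\beta\in B_k(\alpha)$, that is proportional to $e^{-\tau k-\langle\xi,\alpha\rangle}$. Conditioning on $\alpha$ and applying Lemma 1, we obtain
$$\tilde P(|\beta|+d>x)\ge e^{-\tau\ell}P(\rho G_d/\tau>x),\qquad x\ge0.\tag{8}$$
The normalizing constant of $\tilde P$ is at least $1$. Since $\tau\ge c^{-n-2}$ and $m=c^{n+3}$,
$$\delta_c:=\tilde P(k>m)\le\sum_{k>m}N_ke^{-\tau k}=O\big(e^{-c/2}c^{(n+1)(n+2)}\big)\longrightarrow0.$$

We now bound $|\beta|$ from above. Replace the frame by one whose elements have distinct least exponents $(\alpha_j,\beta_j)$ on each level. It is adapted to $v$, with $v(s_j)=\langle\xi,\alpha_j\rangle$, so it still gives a minimizer. Its probabilities $p_j$ are those of $\tilde P$ conditioned on $\{k\le m\}$.

Let $v_\varepsilon$ be the valuation with weights $\xi$ on $\zeta$ and weight $\varepsilon$ on each $\theta_i$. Then $A(v_\varepsilon)=A(v)+d\varepsilon$. The numbers $\langle\xi,\alpha\rangle$ form a discrete set, so for small $\varepsilon>0$,
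$$v_\varepsilon(s_j)=v(s_j)+\varepsilon|\beta_j|\qquad\text{for all }j.$$
The right derivative of $\Phi_c(\mathbf s,v_\varepsilon,\tau)$ at $\varepsilon=0$ is nonnegative. This means that
$$\sum_jp_j|\beta_j|\le cd.\tag{9}$$

Conditioning on $\{k\le m\}$ lowers the left-hand side of (8) by at most $\delta_c$. Fix $R>0$, integrate over $0\le x\le R/\tau$ and use (9). This gives
$$\tau(c+1)d\ge e^{-\tau\ell}\,\mathbb E\min\{\rho G_d,R\}-R\delta_c.$$
Let $c\to\infty$ along our sequence, so that $\tau\to0$, and then let $R\to\infty$. We obtain $(n+1)d\ge\rho\,\mathbb EG_d=\rho d$. □

**4. Splitting normed lattices.** A *normed lattice* $L$ is a lattice of full rank in a finite-dimensional normed space. We write $\mu(L)$ for its covering radius. We write $\operatorname{vol}(L)$ for the volume of the unit ball divided by the determinant of the lattice, with $\operatorname{vol}(L)=1$ in rank zero.

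A lattice subspace $F$ is a normed lattice with the induced norm, and $L/F$ is a normed lattice with the quotient norm. Isometrically, $(L/F)^*=F^\perp$ and $F^*=L^*/F^\perp$. If $F\subset F'$, the norm on $F'/F$ is the same whether we view it as a quotient of $F'$ or as a subspace of $L/F$.

Let $L$ have rank $n$ and let $F$ have codimension $d$. Then
$$\mu(L)\le\mu(F)+\mu(L/F),\tag{10}$$
$$\operatorname{vol}(L)\le\operatorname{vol}(F)\operatorname{vol}(L/F)\le\binom nd\operatorname{vol}(L),\tag{11}$$
$$n!\operatorname{vol}(L)\operatorname{vol}(L^*)\ge\pi^n.\tag{12}$$
Inequality (10) follows by approximating first in $L/F$ and then in $F$. The left inequality in (11) holds because central sections of a symmetric body are the largest among parallel ones, and the right one is due to Rogers and Shephard [24]. Inequality (12) is Kuperberg's form of the Bourgain–Milman theorem [16].

We first split all but a quarter of the dimensions.

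PROPOSITION 7. *Let $L$ have rank $n\ge1$, and let $tt^*\ge2500\,n$. There are lattice subspaces $F_-\subset F_+$ such that*
$$\mu(F_-)\le t,\qquad\mu(F_+^\perp)\le t^*,\qquad\dim(F_+/F_-)\le n/4.$$

PROOF. Put $r=32e/t$. Let $M$ maximize $\operatorname{vol}(M)/r^{\dim M}$ over all lattice subspaces, including $\{0\}$. The maximum exists because only finitely many sublattices have determinant below a given bound.

Apply Theorem 3 to $M$, with parameter $t$. We get $F_-\subset M$ with $\mu(F_-)\le t$ and
$$d!\operatorname{vol}(M/F_-)\le(4n/t)^d,\qquad d=\dim(M/F_-).$$
By (11) and the choice of $M$,
$$\operatorname{vol}(M/F_-)\ge\operatorname{vol}(M)/\operatorname{vol}(F_-)\ge r^d.$$
Since $d!\ge(d/e)^d$, we conclude that $d\le4en/(rt)=n/8$.

Next apply Theorem 3 to $M^\perp$, with parameter $t^*$. The resulting subspace has the form $F_+^\perp$ with $F_+\supset M$, and $M^\perp/F_+^\perp=(F_+/M)^*$. Thus $\mu(F_+^\perp)\le t^*$ and
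$$k!\operatorname{vol}\big((F_+/M)^*\big)\le(4n/t^*)^k,\qquad k=\dim(F_+/M).$$
Suppose that $k\ge1$. By (11) and the choice of $M$,
$$\operatorname{vol}(F_+/M)\le\binom nk\frac{\operatorname{vol}(F_+)}{\operatorname{vol}(M)}\le\Big(\frac{enr}k\Big)^k.$$
Multiplying the last two estimates and using (12), we find that
$$k\le\frac{4ern^2}{\pi t^*}=\frac{128e^2n^2}{\pi tt^*}\le\frac n8.$$
Hence $\dim(F_+/F_-)=d+k\le n/4$. □

PROOF OF THEOREM 2. We argue by induction on the rank, the case of rank zero being trivial. Apply Proposition 7 with parameters $t/2$ and $t^*/2$. The normed lattice $L'=F_+/F_-$ has rank at most $n/4$, and
$$(t/2)(t^*/2)\ge10^4\cdot n/4.$$
So the inductive hypothesis applies to $L'$ with parameters $t/2$ and $t^*/2$. It gives a lattice subspace $F$ with $F_-\subset F\subset F_+$ and
$$\mu(F/F_-)\le t/2,\qquad\mu\big((F_+/F)^*\big)\le t^*/2.$$
Since $(F_+/F)^*=F^\perp/F_+^\perp$, two applications of (10) give $\mu(F)\le t$ and $\mu(F^\perp)\le t^*$. □

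4.1. *An application: successive minima.* The splitting produces short independent vectors on both sides, and their numbers add up to $n$.

PROOF OF THEOREM 1(i). Let $0<t<\lambda_i(\Lambda,K)/2$, and apply Theorem 2 with $t^*=10^4n/t$. By (1), the subspace $F$ is spanned by lattice vectors of norm at most $2t$. Hence $\dim F\le i-1$, and $\dim F^\perp\ge n+1-i$. By (1) again, $\lambda_{n+1-i}(\Lambda^*,K^\circ)\le2t^*$. Letting $t$ increase to $\lambda_i(\Lambda,K)/2$ proves the claim with $C=4\cdot10^4$. □

4.2. *An application: Kronecker's theorem.* Here we need the covering radius of $F^\perp$, and not only its successive minima. It allows us to lift a slowly varying character to a linear functional.

LEMMA 8. *Let $\Gamma$ be a lattice of full rank in a normed space $X$, with covering radius at most $r>0$. Let $\chi:\Gamma\to\mathbb R/\mathbb Z$ be a homomorphism with $\|\chi(y)\|_{\mathbb T}\le\varepsilon\|y\|$ for all $y$, where $0<12r\varepsilon\le1$. Then there is a linear functional on $X$, of norm at most $8\varepsilon$, that agrees with $\chi$ modulo $1$ on $\Gamma$.*

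PROOF. Let $\tilde\chi(y)\in(-1/2,1/2]$ represent $\chi(y)$. For $y\in\Gamma$ let $U_y$ be the open ball of radius $2r$ around $y$. The functions
$$g_y(z)=\frac{(2r-\|z-y\|)_+}{\sum_{y'\in\Gamma}(2r-\|z-y'\|)_+}$$
form a continuous partition of unity.

If $U_y$ meets $U_{y'}$, then $|\tilde\chi(y-y')|<4r\varepsilon\le1/3$. So if $U_y,U_{y'},U_{y''}$ have a common point, the integer
$$\tilde\chi(y-y')+\tilde\chi(y'-y'')-\tilde\chi(y-y'')$$
is zero. It follows that the formula
$$\Psi(z)=\chi(y')+\sum_yg_y(z)\,\tilde\chi(y-y'),\qquad z\in U_{y'},$$
defines a continuous map $\Psi:X\to\mathbb R/\mathbb Z$. It satisfies $\Psi(z+y)=\Psi(z)+\chi(y)$ for $y\in\Gamma$.

Lift $\Psi$ to a continuous function $\tilde\Psi:X\to\mathbb R$. The difference $\ell(y)=\tilde\Psi(z+y)-\tilde\Psi(z)$ does not depend on $z$. Hence it is additive in $y$, and it equals $\chi(y)$ modulo $1$.

On each ball $U_{y'}$ the oscillation of $\tilde\Psi$ is at most $8r\varepsilon$, and every segment of length at most $r$ lies in such a ball. Therefore $|\ell(y)|\le8r\varepsilon(\|y\|/r+1)$. Replacing $y$ by its multiples gives $|\ell(y)|\le8\varepsilon\|y\|$. The linear extension of $\ell$ to $X$ satisfies the same bound, by density of the lattice directions. □

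PROOF OF THEOREM 1(ii). Let $\varepsilon$ be the supremum in the statement. If $\varepsilon=0$, then $x\in\Lambda$. Otherwise apply Theorem 2 with
$$t^*=\frac1{12\varepsilon},\qquad t=12\cdot10^4\,n\varepsilon.$$
Lemma 8 applies to the character $y\mapsto\langle x,y\rangle$ modulo $1$ of the lattice $\Lambda^*\cap F^\perp$. By the Hahn–Banach theorem, there is $x'\in\mathbb R^n$ with $\|x'\|_K\le8\varepsilon$ and
$$\langle x-x',y\rangle\in\mathbb Z\qquad\text{for all }y\in\Lambda^*\cap F^\perp.$$
This says that $x-x'\in\Lambda+F$. Every point of $F$ is within distance $t$ of $\Lambda$, so
$$\operatorname{dist}_K(x,\Lambda)\le8\varepsilon+t\le13\cdot10^4\,n\varepsilon.\qquad\square$$

REMARK. We have not tried to optimize the constants. The lower bound of [4] shows that the order $n$ in Theorem 1 cannot be improved for any $K$. By the proofs above, the same is true of Theorem 2.
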